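# The rank cost of strategyproofness is log\* n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $n$ agents rank $n$ objects independently and uniformly at random. The best assignment has bounded expected average rank, while the standard strategyproof mechanisms give about $\ln n$. We show that the optimum over all strategyproof mechanisms is $\log^* n+O(1)$, where $\log^*$ is the iterated logarithm. The lower bound uses only upper invariance, one of the three axioms into which Mennle and Seuken decompose strategyproofness, so it covers every partially strategyproof mechanism. The upper bound is attained by a fully strategyproof fractional draft with two rounds. We also prove that the probabilistic serial mechanism has expected average rank $\log^* n+O(1)$. Finally, we determine the strategyproof optimum, up to an additive constant, for any common capacity and any number of spare seats.

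## 1. Introduction

Assignment mechanisms are often judged by the average rank that agents give to the objects they receive. How much of this objective must be given up to make truthful reporting a dominant strategy? The standard benchmark is the *uniform market*, in which $n$ agents have independent, uniformly random rankings of $n$ objects.

### Previous results

**Without incentive constraints**, the optimal expected average rank is at most $2+o(1)$ (Parviainen [17]; see also Nikzad [14]). Nikzad showed that the rank-minimizing assignment can be implemented with Bayesian incentives, but not in dominant strategies.

**The standard strategyproof mechanisms have logarithmic average rank.** Random serial dictatorship (RSD) gives exactly $(1+1/n)H_n-1\sim\ln n$ (Knuth [11]). By a theorem of Bade [1], so does every deterministic mechanism that is strategyproof, non-bossy and Pareto efficient. Deferred acceptance with random priorities also gives $(1+o(1))\ln n$ (Wilson [19], Pittel [18]). Ortega and Klein [15] study this gap between a constant and $\ln n$ as the cost of strategyproofness. Basteck and Ehlers [2] constructed fair, efficient and strategyproof mechanisms that are not welfare-equivalent to RSD.

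**A manipulable mechanism with doubly logarithmic average rank** was recently identified by Ortega, Zhao and Ziegler [16], who prove an $O(\log\log n)$ bound for efficiency-adjusted deferred acceptance.

These results leave the strategyproof optimum open. To my knowledge, no strategyproof mechanism with average rank $o(\log n)$ was known, and no lower bound excluded a constant.

### New results

Let $\tau_0=1$ and $\tau_{j+1}=2^{\tau_j}$, and put $\log^*x=\min\{j\ge0:\tau_j\ge x\}$. Write $\operatorname{AR}(f)$ for the expected average rank under a mechanism $f$. The incentive axioms are defined in Section 2.

**Theorem 1.** *In the uniform market with $n\ge2$ agents and $n$ objects:*

*(a) Every upper invariant mechanism $f$ has $\operatorname{AR}(f)\ge\log^*n-5$. This includes every strategyproof or partially strategyproof mechanism.*

*(b) There is an anonymous, neutral and strategyproof mechanism $f$ with $\operatorname{AR}(f)\le\log^*n+22$.*

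*(c) The probabilistic serial mechanism has $\operatorname{AR}(\mathrm{PS})=\log^*n+O(1)$.*

So bounded average rank is incompatible with strategyproofness, but almost all of the logarithmic loss is avoidable. Relaxing strategyproofness to partial strategyproofness, of any positive degree, gains at most an additive constant. Part (c) also separates PS from RSD, although the two are asymptotically equivalent when a fixed set of objects has many copies [6].

Parts (a) and (b) extend to markets with capacities and spare seats.

**Theorem 2.** *Let $n$ agents have independent uniform rankings of $m\ge2$ objects with $q$ seats each, where $s=mq-n\ge0$. Put*
$$D=\frac{mq}{s+q},\qquad \Lambda=\max\{0,\ \log^*D-\log^*q\}.$$
*Every upper invariant mechanism has $\operatorname{AR}\ge\Lambda-5$. Some anonymous, neutral and strategyproof mechanism has $\operatorname{AR}\le\Lambda+47$.*

### Ideas and their sources

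The starting point is Mennle and Seuken's idea [13] of splitting strategyproofness into swap monotonicity, upper invariance and lower invariance, and studying the axioms separately. Their decomposition has a precursor in Gibbard [8], and upper invariance is due to Hashimoto et al. [9].

We read upper invariance as a stopping rule. The probability of sending an agent past her first $r-1$ choices is fixed without knowledge of her $r$-th choice. About an $e^{-K}$ fraction of the objects are in nobody's top $K$, and these objects must be assigned. Finding takers for them without looking ahead costs about one unit of average rank, incurred between positions $K$ and $16^K$. There are $\log^*n-O(1)$ disjoint ranges of this form.

For the upper bound, we split every object in half and allocate the two halves in separate drafts that run in opposite orders. Each agent takes a large share early in one draft and a small share late in the other. The leftovers are thereby spread over many agents, and no agent can influence her own options.

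Each draft is a sequential version of the eating procedure of Bogomolnaia and Moulin [3]. Reversing the order is familiar from course allocation [4], where the rounds share one supply and the mechanism is manipulable. The analysis uses deferred decisions [10, 19] and an exponential potential of the kind common in load balancing. Iterated logarithms also arise in parallel load balancing [12].

## 2. Model

We use the setting of Theorem 2. Theorem 1 concerns the case $q=1$, $m=n$, in which $D=n$. Note that always $D\le m$ and $\tau_j\ge j+1$.

Agent $i$ reports a strict ranking $P_i$ of all objects, and $P_i(r)$ denotes its $r$-th entry. A *mechanism* $f$ maps each profile $P$ to a nonnegative matrix $(f_{i,a}(P))$ whose rows sum to $1$ and whose columns sum to at most $q$. By the Birkhoff–von Neumann theorem and its extensions [5], such a matrix gives the marginals of a lottery over feasible deterministic assignments. Define
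$$\operatorname{AR}(f)=\mathbb E\Big[\frac1n\sum_{i=1}^n\sum_{r=1}^m r\,f_{i,P_i(r)}(P)\Big],$$
where the $P_i$ are independent and uniform.

A mechanism is *strategyproof* if, for all reports of the others and all $k$, truthful reporting maximizes an agent's probability of receiving one of her true top $k$ objects. Equivalently, truthful reporting is a dominant strategy for every expected-utility maximizer. It is *anonymous* if it commutes with relabeling the agents, and *neutral* if it commutes with relabeling the objects.

Suppose an agent swaps two adjacent objects in her report, moving $b$ above $a$. The mechanism is:

- *upper invariant* if this never changes her probabilities for objects above the pair;
- *lower invariant* if this never changes her probabilities for objects below the pair;
- *swap monotonic* if either her lottery is unchanged or her probability for $b$ strictly increases.

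A mechanism is *partially strategyproof* if there is $\gamma>0$ such that truthful reporting is dominant for every agent whose utility, normalized to have minimum zero, satisfies $u(b)\le\gamma u(a)$ whenever she prefers $a$ to $b$. The constant $\gamma$ may depend on the size of the market.

We use the following results of Mennle and Seuken [13]. A mechanism is strategyproof if and only if it satisfies all three axioms. It is partially strategyproof if and only if it is swap monotonic and upper invariant. The probabilistic serial mechanism is partially strategyproof.

## 3. The lower bound

Fix an upper invariant mechanism $f$, and define
$$T_{i,r}=\sum_{k\ge r}f_{i,P_i(k)}(P),\qquad p_r=\frac1n\sum_i\mathbb E\,T_{i,r}.$$
Then $1=p_1\ge p_2\ge\dots\ge p_m\ge0$ and $\operatorname{AR}(f)=\sum_r p_r$.

Two rankings with the same first $r-1$ entries are connected by adjacent swaps within positions $r,\dots,m$. These swaps do not change the agent's probabilities for her first $r-1$ objects. Hence
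$$T_{i,r}\ \text{ is a function of }P_{-i}\text{ and }P_i(1),\dots,P_i(r-1).\tag{1}$$
This is the only use of incentives in the lower bound.

**Lemma 3.** *Let $K\ge1$ be an integer and let $L=16^{qK}$. If $L^4\le D$, then*
$$A:=\sum_{r=K+1}^{L}p_r\ \ge\ 1-\frac3{\sqrt L}.$$

*Proof.* Let $U$ be the set of objects in no agent's top $K$. Let $U_i\supseteq U$ be the set of objects in the top $K$ of no agent other than $i$. Put
$$\mu=\mathbb E|U_i|=m(1-K/m)^{n-1},$$
so that $\mathbb E|U|=(1-K/m)\mu$.

Two given distinct objects both lie in $U_i$ with probability
$$\Big(\frac{(m-K)(m-K-1)}{m(m-1)}\Big)^{n-1}\le(1-K/m)^{2(n-1)}.$$
Therefore $\operatorname{Var}|U_i|\le\mu$. Since $0\le T_{i,r}\le1$, it follows that
$$\mathbb E\big[T_{i,r}|U_i|\big]\le\mu\,\mathbb E\,T_{i,r}+\sqrt\mu.\tag{2}$$

The total unused capacity is $s$, so the objects in $U$ receive total probability at least $q|U|-s$. Every agent ranks these objects after position $K$. Thus, at every profile,
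$$q|U|-s\le\sum_i\Big(\sum_{r=K+1}^L T_{i,r}\,\mathbf 1[P_i(r)\in U_i]+T_{i,L+1}\Big).\tag{3}$$

Fix $r\le L$, and condition on $P_{-i}$ and $P_i(1),\dots,P_i(r-1)$. This determines $U_i$ and, by (1), also $T_{i,r}$. The object $P_i(r)$ is uniform among the $m-r+1$ remaining objects, so it lies in $U_i$ with probability at most $|U_i|/(m-L)$.

Monotonicity of $p_r$ gives $p_{L+1}\le A/(L-K)\le2A/L$. Taking expectations in (3) and using (2), we obtain
$$q(1-K/m)\mu-s\le\frac{n}{m-L}\big(\mu A+L\sqrt\mu\big)+\frac{2nA}{L}.$$
Divide by $q\mu$ and use $n\le mq$:
$$1-\frac Km-\frac{s}{q\mu}\le\frac m{m-L}\Big(A+\frac L{\sqrt\mu}\Big)+\frac{2mA}{L\mu}.\tag{4}$$

We have $m\ge D\ge L^4$ and $s/q\le m/D$. The inequality $1-x\ge4^{-x}$ on $[0,1/2]$ gives $\mu\ge m4^{-qK}=m/\sqrt L$. Consequently
$$\frac Km\le\frac Lm\le L^{-3},\qquad \frac s{q\mu}\le L^{-3},\qquad \frac L{\sqrt\mu}\le L^{-3/4},\qquad\frac{2m}{L\mu}\le\frac2{\sqrt L}.$$
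Multiplying (4) by $1-L/m$ now yields
$$1-3L^{-3}\le A+L^{-3/4}+2A/\sqrt L.$$
If $A\ge1$ there is nothing to prove. Otherwise the lemma follows because $3L^{-3}+L^{-3/4}\le L^{-1/2}$ for $L\ge16$. ∎

**Proof of the lower bounds in Theorems 1 and 2.** Let $h=\log^*q$ and $J=\log^*D-h-5$. We may assume $J\ge1$. Define $K_0=1$ and $K_{j+1}=16^{qK_j}$. We claim that
$$8qK_j\le\tau_{h+j+3}.$$
For $j=0$, this follows from $q\le\tau_h$ and $\tau_{k+1}\ge2\tau_k$. The induction step is
$$8qK_{j+1}=8q\,2^{4qK_j}\le2^{8qK_j}\le\tau_{h+j+4}.$$

For $j\le J$ we therefore have $K_j^4\le2^{4K_j}\le\tau_{h+j+4}<D$. So Lemma 3 applies to each of the disjoint ranges $(K_{j-1},K_j]$, for $j=1,\dots,J$. Since $K_j\ge16^j$,
$$\operatorname{AR}(f)\ge p_1+\sum_{j=1}^J\big(1-3\cdot4^{-j}\big)\ge J.\qquad∎$$

## 4. A strategyproof mechanism that matches the bound

### 4.1 The split draft

Fix weights $w_1,\dots,w_n\in[0,1]$ satisfying
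$$w_k+w_{n+1-k}=1\quad\text{for all }k.\tag{5}$$
The weights sum to $n/2$.

A *round* starts with a fresh supply of $q/2$ of every object. The agents act one at a time. The agent in position $k$ takes total mass $w_k$ greedily: she takes as much as she needs of her best available object, moves to her next available object if that one runs out, and so on. The total supply is $mq/2\ge n/2$, so every agent obtains her full weight.

The **split draft** runs one round in the order $1,\dots,n$ and another, with its own supply, in the order $n,\dots,1$. It sets $f_{i,a}$ equal to the total mass of $a$ taken by $i$ in the two rounds.

**Lemma 4.** *For any weights satisfying (5), the split draft is feasible, neutral and strategyproof.*

*Proof.* Agent $i$ receives total mass $w_i+w_{n+1-i}=1$, and at most $q$ of each object is used. Neutrality is immediate.

The supply that $i$ faces in the first round depends only on the reports of agents $1,\dots,i-1$. The supply she faces in the second round depends only on the reports of agents $i+1,\dots,n$. Neither depends on her own report.

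Suppose she faces supply $(\sigma_a)$ and has weight $w$ in some round. Let $S$ be the set of her true top $k$ objects. Under any report she obtains at most $\min\{w,\sum_{a\in S}\sigma_a\}$ from $S$ in that round. Truthful reporting attains this bound, for every $k$ and in both rounds. ∎

Averaging over all relabelings of the agents makes the mechanism anonymous. This preserves feasibility, neutrality, strategyproofness and $\operatorname{AR}$.

### 4.2 The cost of a block of agents

Say that taking mass $x$ of one's $r$-th choice *costs* $rx$. Then $\operatorname{AR}$ is the expected total cost of the two rounds, divided by $n$.

**Lemma 5.** *Consider a block of consecutive positions in one round, each of weight at most $w$, where $w>0$. Suppose that at least a fraction $\delta>0$ of the round's initial supply remains after the block. Then, for every $\eta>0$, the expected total cost of the block is at most*
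$$\frac{mq}2\,(1+\eta)\Big(1+\frac{2w\ln(1/\delta)}{q\eta}\Big).$$

*Proof.* Divide each agent's turn into *steps*. In a step, the agent has outstanding demand $d\in(0,w]$. She finds her best available object $a$ and takes $\min\{d,\sigma_a\}$ of it, where $\sigma$ is the current supply. Let $t$ be the number of available objects just before the step.

Each step finishes a turn or exhausts an object. So there are at most $n+m$ steps, and we may sum conditional expectations over them.

*Cost of the steps.* Suppose an agent's steps have outstanding demands $d_1,\dots,d_g$ and reach positions $r_1<\dots<r_g$ in her ranking. With $r_0=0$ and $d_{g+1}=0$, her cost is
$$\sum_{k=1}^g r_k(d_k-d_{k+1})=\sum_{k=1}^g d_k(r_k-r_{k-1}).$$

Reveal each ranking only as far as this round needs it. Before the agent's $k$-th step, her $r_{k-1}$ revealed objects are all exhausted. The rest of her ranking is a uniform ordering of the other objects, which include all $t$ available ones.

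Conditionally on the past, the object she finds is therefore uniform among the available objects. Moreover, the conditional expectation of $r_k-r_{k-1}$ is
$$\frac{m-r_{k-1}+1}{t+1}\le\frac{m+1}{t+1}\le\frac mt.$$
Hence
$$\mathbb E[\text{cost of the block}]\le m\,\mathbb E\sum_{\text{steps of the block}}\frac dt.\tag{6}$$

*A potential.* Put $\theta=\eta/w$ and
$$\Phi=\sum_{a:\ \sigma_a>0}e^{\theta\sigma_a}.$$
This is positive throughout the block, because supply remains at its end. A step on object $a$ either multiplies the term of $a$ by $e^{-\theta d}$ or deletes it.

Let $\Phi'$ be the value after the step. We use $\ln x\le x-1$, the uniformity of $a$, and $1-e^{-y}\ge y/(1+y)$ for $y\ge0$. Since $\theta d\le\eta$, these give
$$\mathbb E[\ln\Phi-\ln\Phi'\mid\text{past}]\ \ge\ \mathbb E\Big[1-\frac{\Phi'}\Phi\ \Big|\ \text{past}\Big]\ \ge\ \frac{1-e^{-\theta d}}t\ \ge\ \frac\theta{1+\eta}\cdot\frac dt.$$

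At the start of the block, $\Phi\le me^{\theta q/2}$. At its end at least $\delta m$ objects are available, so $\Phi\ge\delta m$. Summing over the steps gives
$$\mathbb E\sum\frac dt\le(1+\eta)\Big(\frac q2+\frac{\ln(1/\delta)}\theta\Big).$$
Together with (6), this proves the lemma. ∎

Thus agents of small weight $w$ can reduce the remaining supply to a fraction that is nearly exponentially small in $1/w$, at a total cost close to $mq/2$. We now iterate this.

### 4.3 Choice of weights

**Proof of Theorem 1(b) and the upper bound in Theorem 2.**

RSD handles two easy cases. If $n<32$, the $k$-th dictator receives one of her top $k$ objects, so $\operatorname{AR}\le16$. If $n<mq/2$, more than $m/2$ objects are available to every dictator, so $\operatorname{AR}\le2$. From now on assume $n\ge32$ and $n\ge mq/2$. Then $1\le D\le m\le2n$.

Let $\ell$ be the largest integer with $\tau_\ell\le q$. Define
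$$J=\max\{1,\ \log^*D-\ell\},\qquad \delta_j=\frac1{16^j\,\tau_{\ell+j}}\quad(j\ge1).$$
Then $J\le\Lambda+1$, $J\le D$, and $\delta_J\le1/(16D)$. For every $j\ge0$,
$$\ln(1/\delta_{j+1})=\big(4(j+1)+\tau_{\ell+j}\big)\ln2\le\tfrac72\,\tau_{\ell+j}.\tag{7}$$
We also have $n\ge2^{J+1}$. For $J\le4$ this holds because $n\ge32$. For $J\ge5$ it follows from $2n\ge D>\tau_{J-1}\ge2^{J+2}$.

*Blocks and weights.* Let $G_0$ consist of the first $\lceil n/2\rceil$ positions. Partition the remaining $\lfloor n/2\rfloor$ positions into consecutive blocks $G_1,\dots,G_J$ with
$$|G_j|\ge\lfloor n/2^{j+1}\rfloor\ge n/2^{j+2}.$$
This is possible because the floors sum to less than $n/2$.

For $1\le j<J$, divide total weight $\frac n2(\delta_j-\delta_{j+1})$ equally within $G_j$. Divide total weight $\frac n2\delta_J$ equally within $G_J$. For $j\ge1$, every weight in $G_j$ is then at most
$$2^{j+1}\delta_j\le\tfrac18.\tag{8}$$
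The weights in $G_0$ are determined by (5), and they lie in $[0,1]$.

For $0\le j<J$, the supply left after $G_j$ is $(n\delta_{j+1}+s)/2$. This is at least a fraction $\delta_{j+1}$ of the initial supply $(n+s)/2$.

*The block $G_0$.* Apply Lemma 5 with $w=1$ and $\eta=2$. By (7) and $\tau_\ell\le q$, the expected cost is at most $\frac{mq}2\cdot\frac{27}2$.

*The blocks $G_j$ with $1\le j<J$.* Apply Lemma 5 with $\eta=2^{-j}$. By (7) and (8), the expected cost is at most
$$\frac{mq}2\,(1+2^{-j})(1+14\cdot4^{-j}).\tag{9}$$

*The block $G_J$.* If $s\ge q$, the fraction left at the end of the round is $s/(mq)\ge1/(2D)\ge\delta_{J+1}$. The same argument then gives (9) for $j=J$. If $s<q$, then $m<2D$. Every rank is at most $m$, so the block costs at most $m\cdot n\delta_J/2\le n/16$, and (9) again holds.

*The total.* The two rounds have the same expected cost, and
$$\sum_{j\ge1}\big(2^{-j}+14\cdot4^{-j}+14\cdot8^{-j}\big)=\frac{23}3.$$
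Therefore
$$\operatorname{AR}\le\frac{mq}n\Big(J+\frac{27}2+\frac{23}3\Big)\le\frac{mq}n\,(J+22).$$

If $q=1$ and $m=n$, then $\ell=0$ and $J=\log^*n$. This proves Theorem 1(b).

In general, $mq/n=1+s/n\le2$ and $s/n\le2/D$. Hence
$$\operatorname{AR}\le J+\frac{2J}D+44\le\Lambda+47.\qquad∎$$

## 5. The probabilistic serial mechanism

Let $q=1$ and $m=n$. In PS [3], each agent eats her best available object at unit speed during the time interval $[0,1)$. The amounts she eats are her assignment probabilities. PS is upper invariant, so Theorem 1(a) gives the lower bound in Theorem 1(c). It remains to prove the upper bound.

### 5.1 A coupling

Let $\xi_1,\xi_2,\dots$ be independent uniform objects. An agent needs a new object at time $0$, and again whenever her object runs out before time $1$. At such a moment she reads unused terms of the sequence until she finds an available object, and starts eating it. Agents who need an object at the same moment read in index order.

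Let her ranking begin with the distinct objects she has read, in order of first appearance, and complete it uniformly at random. Each object that is new to her is uniform among those she has not yet read, conditionally on the past. So the rankings are independent and uniform, and the process is PS on these rankings.

Let $X(z)$ be the number of terms read up to and including time $z$, and put $Y(z)=X(z)/n$. The rank of an agent's current object is at most the number of terms she has read, and at most $n$. Thus
$$\operatorname{AR}(\mathrm{PS})\le\mathbb E\int_0^1\min\{Y(z),n\}\,dz.\tag{10}$$

Let $N_a(x)$ count the occurrences of $a$ among $\xi_1,\dots,\xi_x$. If $a$ is still available, every agent who has read it is still eating it. Hence:
$$\text{an object }a\text{ available at time }z\text{ has exactly }N_a(X(z))\text{ eaters.}\tag{11}$$

### 5.2 The cost of one range

**Lemma 6.** *Let $K\ge1$ be an integer, let $0<\eta<1$, and put $\beta=e^{-\eta^2K/2}$. Let $L>K$ be an integer or $\infty$, and let $I=\{z\in[0,1):K\le Y(z)<L\}$. Then*
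$$\mathbb E\int_I\min\{Y(z),n\}\,dz\le\frac1{1-\eta}+\begin{cases}2L^2\sqrt\beta&\text{if }L<\infty,\\ n^2\beta&\text{if }L=\infty.\end{cases}$$

*Proof.* Call an object $a$ *bad* if $N_a(x)<(1-\eta)x/n$ for some integer $x\ge Kn$. We have
$$\mathbb E\,e^{-\eta\mathbf 1[\xi_x=a]}=1-\frac{1-e^{-\eta}}n\le e^{-(\eta-\eta^2/2)/n}.$$
So
$$Z_x=\exp\big(-\eta N_a(x)+(\eta-\eta^2/2)\,x/n\big)$$
is a nonnegative supermartingale with $Z_0=1$. If $a$ is bad, then $Z_x\ge e^{\eta^2K/2}$ for some $x$. The maximal inequality for nonnegative supermartingales gives $\Pr[a\text{ is bad}]\le\beta$.

The set $I$ is an interval, since $Y$ is nondecreasing. Let $F$ be the event that, at some time in $I$, every available object is bad.

Suppose that $F$ does not occur, and take any $z\in I$. Some object that is not bad is available at time $z$. By (11), it was eaten at rate at least $(1-\eta)Y$ throughout $I\cap[0,z]$. Its supply is $1$, so
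$$(1-\eta)\int_{I\cap[0,z]}Y\le1.$$
Letting $z$ increase to $\sup I$ gives $\int_IY\le1/(1-\eta)$.

It remains to bound the contribution of $F$. If $L=\infty$, then $\Pr[F]\le n\beta$, and the integral is always at most $n$.

If $L<\infty$, the integral is always at most $L$. On $F$ there is a time in $I$ at which all $n$ agents eat bad objects. By (11), this implies $\sum_{a\text{ bad}}N_a(Ln)\ge n$. The variable $N_a(Ln)$ is binomial with mean $L$, so its second moment is at most $L^2+L$. The Markov and Cauchy–Schwarz inequalities give
$$\Pr[F]\le\frac1n\sum_a\mathbb E\big[\mathbf 1[a\text{ is bad}]\,N_a(Ln)\big]\le\sqrt{\beta(L^2+L)}\le2L\sqrt\beta.\qquad∎$$

**Proof of Theorem 1(c).** Let $J=\log^*n$, and put
$$K_j=64\cdot4^j\tau_j,\qquad\eta_j=2^{-j},\qquad\beta_j=e^{-\eta_j^2K_j/2}=e^{-32\tau_j}.$$
The times with $Y<K_1=512$ contribute at most $512$ to (10). Apply Lemma 6 with $\eta_j$ to $[K_j,K_{j+1})$ for $1\le j<J$, and with $\eta_J$ to $[K_J,\infty)$.

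Since $K_{j+1}\le64\cdot8^{\tau_j}$ and $n\le\tau_J$, the error terms satisfy
$$2K_{j+1}^2\sqrt{\beta_j}\le2^{13}\big(64e^{-16}\big)^{\tau_j}\le2^{-j},\qquad n^2\beta_J\le\tau_J^2e^{-32\tau_J}\le2^{-J}.$$
Also $1/(1-\eta_j)\le1+2\cdot2^{-j}$. Therefore
$$\operatorname{AR}(\mathrm{PS})\le512+\sum_{j=1}^J\big(1+3\cdot2^{-j}\big)\le\log^*n+515.\qquad∎$$

## 6. Concluding remarks

**Upper invariance cannot be dropped.** The other half of partial strategyproofness, swap monotonicity, is compatible with bounded average rank. In the market of Theorem 1, use the exponential mechanism of differential privacy (see [7]): choose a matching with probability proportional to $e^{-nc}$, where $c$ is its total reported rank.

When an agent moves $b$ above an adjacent $a$, the matchings that give her $b$ gain weight, those that give her $a$ lose weight, and all others are unchanged. So the mechanism is swap monotonic.

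If $Z$ is the normalizing constant, the entropy of this distribution is $n\,\mathbb E c+\ln Z$, which is at most $\ln n!$. Also $\ln Z\ge-n\min c$. Hence $\mathbb Ec\le\min c+\ln n$ at every profile, and $\operatorname{AR}\le2+o(1)$ by [17].

**Scope.** The additive constants have not been optimized, and the explicit upper bounds fall below the value for RSD only in very large markets. The split draft is not ex-post efficient: in the market of Theorem 1, an agent can miss her first choice even when all first choices differ. PS is ordinally efficient and envy-free [3], but is only partially strategyproof. Whether a fully strategyproof and ex-post efficient mechanism can achieve $O(\log^*n)$ remains open.
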